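\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\def\R{\mathbb R}
\def\St{\widetilde S}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{A Compact Version of the Theorems of Hilbert and Efimov}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
Let $S$ be a complete surface with Gauss curvature $K\le -1$. We prove that if $\pi_1(S)$ is not cyclic, then already some compact part of $S$ has no $C^2$ isometric immersion in $\R^3$. For orientable $S$ the condition is sharp. The reason is a rigidity theorem: limits of isometric immersions of larger and larger parts of $S$ are ruled, and the rulings foliate $S$ by complete geodesics. The argument does not use Efimov's Theorem, and contains a short proof of it.
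\end{abstract}

\section{Introduction}
Let $S$ be a connected surface with a smooth complete metric $g$ of curvature $K\le-1$. Hilbert \cite{H} showed for $K=-1$, and Efimov \cite{E,KM} in general, that $S$ has no isometric immersion in $\R^3$. Efimov's Theorem needs only two derivatives. Dorfmeister and Sterling \cite{DS} use this to carry Hilbert's Theorem over to their $C^{1M}$-immersions. Mendon\c{c}a \cite{M} and G\'alvez, Mart\'{\i}nez and Teruel \cite{GMT} extend Efimov's method to single complete ends.

All of these results depend on what happens at infinity. For simply connected $S$ this cannot be avoided, because Poznyak \cite{P} proved that every compact part of $S$ does have a smooth isometric immersion. What is known for large discs is that their principal curvatures must be large; see Venkataramani \cite{V} for exponential bounds. The literature is surveyed in \cite{R,HH}.

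We show that multiply connected surfaces behave differently. For orientable $S$ we prove that the following are equivalent.
\begin{enumerate}
\item Every compact part of $S$ has a $C^\infty$ isometric immersion in $\R^3$.
\item Every compact part of $S$ has a $C^2$ isometric immersion in $\R^3$.
\item $S$ is foliated by complete geodesics.
\item $S$ is diffeomorphic to a plane or a cylinder.
\end{enumerate}
No lower bound for $K$ and no bound for its derivatives is assumed. When $\pi_1(S)$ is not cyclic we obtain a compact part which cannot be immersed, even after a small change of the metric. To our knowledge no compact surface with boundary and everywhere negative curvature was known to lack a $C^2$ isometric immersion. The proof is by compactness and gives no numerical bound for the size of this part.

The main step is from item 2 to item 3. As in Efimov's work we study the Gauss map $N$. For a $C^2$-immersion it is $C^1$, and we put $K=\det dN$. This is the intrinsic curvature whenever the induced metric is smooth \cite{HW}. Efimov's main lemma says that the spherical image of a complete surface has no concave boundary points. We need a substitute which involves only a bounded part of the surface. We obtain one from a first order minimum principle. The pointwise fact behind it, Lemma \ref{twist}, is of the kind used for planar injectivity theorems in \cite{FGR}.

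The paper is arranged as follows. In Section \ref{fill} we fill in loops of the spherical image within a bounded distance on the surface. In Section \ref{lines} we prove the rigidity theorem. Section \ref{poz} treats planes and cylinders by Poznyak's method. The compact version of Efimov's Theorem is proved in Section \ref{compact}, and Section \ref{ex} illustrates it for $K=-1$.

\section{From Loops on the Sphere to Discs on the Surface}\label{fill}
\subsection{Graph Coordinates}
In this section $M$ is an oriented surface without boundary, not necessarily complete, and $f:M\to\R^3$ is a $C^2$-immersion with $K\le-1$. A subset of $M$ is \emph{$r$-deep} if its closed $r$-neighborhood is compact.

Where $N^3>0$ we put $y=(f^1,f^2)$ and $p=-(N^1,N^2)/N^3$. Both are local diffeomorphisms, and great circles correspond to lines in the $p$-plane. Locally $f^3=\phi(y)$ and $p=\nabla\phi$. Hence
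\begin{equation}\label{MA}
dp=A\,dy,\qquad A=A^T,\qquad \det A=K(1+|p|^2)^2\le-1 ,
\end{equation}
and $|dy|\le|df|\le\sqrt{1+|p|^2}\,|dy|$. A \emph{lift} of a subset $V$ of the $p$-plane is a continuous right inverse of $p$ on $V$. Given a lift, we regard $y$ as a $C^1$ function on $V$.

\begin{lem}\label{twist}
Let $0\ne e\in\R^2$, $\ell=\langle e,p\rangle$ and $w=\det(e,y)$. At every point there is a tangent vector $\xi$ with $d\ell(\xi)+\frac12|dw(\xi)|<0$.
\end{lem}
\begin{proof}
Otherwise $|d\ell(\xi)|\le\frac12|dw(\xi)|$ for all $\xi$. We may assume $e=(1,0)$. Then $A_{11}=0$ and $|A_{12}|\le\frac12$, contrary to (\ref{MA}).
\end{proof}

\subsection{Short Exits}
By a polygon we mean a closed disc bounded by a simple closed polygonal curve.

\begin{lem}\label{exit}
Let $V$ be a polygon with a lift and let $q$ be a vertex of $V$. Let $e_1,e_2$ be independent, $\ell_i=\langle e_i,p-q\rangle$ and $w_i=\det(e_i,y)$. Assume that near $q$ we have $V=\{\ell_1\le0\}\cup\{\ell_2\le0\}$. Let $\Gamma\subset V$ be compact and connected, containing all edges except the two at $q$, and assume $|\ell_1|,|\ell_2|\le h$ on $V\setminus\Gamma$. Then the distance from $q$ to $\Gamma$ within $V$, in the flat metric $dw_1^2+dw_2^2$, is at most $13h$.
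\end{lem}
\begin{proof}
We may assume $q\notin\Gamma$. Let $\rho(m)$ be the distance from $q$ to $m$ in this metric. Let $\rho_i(m)$ be the infimum of $\int|dw_i|$ over paths in $V$ from $q$ to $m$.

First we show that $\rho_i\le2h$ somewhere on $\Gamma$. Minimize $\ell_i+\frac12\rho_i$ over the closure of $V\setminus\Gamma$. The vector given by Lemma \ref{twist} at $q$ points into $V$, so the minimum is negative. It is therefore not attained on the two edges at $q$, where $\ell_i\ge0$. By Lemma \ref{twist} it is not attained at an interior point of $V\setminus\Gamma$. So it is attained on $\Gamma$, and there $\frac12\rho_i\le-\ell_i\le h$.

Next we claim that
\begin{equation}\label{taut}
\rho\le\rho_1+\rho_2 .
\end{equation}
Take two paths $\gamma_1,\gamma_2$ with common endpoints. After pushing them slightly inward we can enclose them in a disc whose boundary is polygonal in the coordinates $w$. Let $\gamma$ be the shortest path in this disc with the same endpoints. For all but finitely many $c$, the components of $\{w_i=c\}$ are straight crosscuts containing no vertex of $\gamma$. A straight segment is the only shortest path between its ends, so $\gamma$ meets each crosscut at most once. Those which it meets separate its endpoints, and are therefore met by $\gamma_i$. Integration over $c$ gives $\int_\gamma|dw_i|\le\int_{\gamma_i}|dw_i|$, and (\ref{taut}) follows.

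Finally let $L=\min_\Gamma\rho$ and assume $L>h$. By (\ref{MA}), $|dw_1\wedge dw_2|\le|d\ell_1\wedge d\ell_2|$, so $V\setminus\Gamma$ has area at most $4h^2$. By the coarea formula some level set $\{\rho=r\}$ with $L-h<r<L$ has length at most $4h$. Since $V$ is a disc and $\Gamma$ is connected, a single component $\kappa$ of this set separates $q$ from $\Gamma$. Thus $\rho_i\le2h$ somewhere on $\kappa$. As $\kappa$ has diameter at most $4h$, we get $\rho_i\le6h$ on all of $\kappa$. Now (\ref{taut}) gives $r\le12h$.
\end{proof}

\subsection{Filling}
\begin{prop}\label{filling}
For each $P\ge1$ there is a constant $C(P)$ with the following property. Let $B=\{|p-b|\le t_0\}$, $t_0\ge0$. Let $\gamma$ be a simple polygonal arc (a simple loop if $t_0=0$) which meets $B$ exactly in its endpoints. Let $W$ be the polygon bounded by $\gamma$ and the radii to its endpoints, and assume $W\subset\{|p|\le P\}$. If the path $\gamma$ lifts to a $C(P)$-deep path $\tilde\gamma$, then $\tilde\gamma$ extends to a lift of $W\setminus\operatorname{int}B$ which stays within distance $C(P)$ of $\tilde\gamma$. In particular $\tilde\gamma$ is closed if $t_0=0$.
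\end{prop}
\begin{proof}
Let $d$ be the distance from $b$ measured within $W$, and let $W_t=\{d\ge t\}$. Then $W_{t_0}=W\setminus\operatorname{int}B$. The polygon $W$ is a CAT(0) space, so geodesics in $W$ are unique and depend continuously on their ends, and $d$ is convex \cite{BH}. Moreover $d$ is piecewise of the form $d(v)+|p-v|$ with $v$ a vertex. So along a straight segment, outside finitely many points,
\begin{equation}\label{dconv}
d''\ge(1-d'^2)/D,\qquad D=2P .
\end{equation}

\emph{The estimate.} Suppose $t>t_0$ and $W_t$ has a lift which agrees with $\tilde\gamma$ on $\gamma\cap W_t$. Let $q$ be an interior point of $W$ with $d(q)>t$. Put
\[\sigma=\min(d(q)-t,1),\qquad \epsilon=\sqrt{\sigma/2D}\le\tfrac12 .\]
Let $\nu$ be the direction in which the geodesic from $b$ arrives at $q$. Let $\tau\perp\nu$ be a unit vector and $e_{1,2}=-\nu\pm\epsilon\tau$. Follow the two rays bounding the wedge $\{\ell_1,\ell_2\ge0\}$ until they first meet $\partial W$. They cut $W$ into two polygons. Let $V$ be the one into which $\nu$ points.

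On either ray $d$ has initial slope at least $-\epsilon$. By convexity and (\ref{dconv}) the slope at distance $s\le D$ from $q$ is at least $-\epsilon+s/2D$. Hence
\[d-d(q)\ge-\epsilon s+s^2/4D\ge s^2/8D-\sigma\]
on the rays. The geodesic from $q$ to $b$ starts outside $V$ and by uniqueness does not meet the rays again, so $b\notin V$. The geodesic from $b$ to any $m\in V$ thus meets a ray at some point $m'$, and
\begin{equation}\label{pocket}
d(m)-d(q)\ge |m'-q|^2/8D+|m-m'|-\sigma .
\end{equation}
In particular $V\subset W_t$.

Let $\Gamma=(V\cap\partial W)\cup\{m\in V: d(m)\ge d(q)+\sigma\}$. This set is connected. Indeed $V\cap\partial W$ is an arc. From any other point of $\Gamma$ we prolong the geodesic from $b$ straight ahead to $\partial V$ and then, if necessary, follow a ray away from $q$. Along the way $d$ increases.

For $m\in V\setminus\Gamma$, (\ref{pocket}) gives $|m'-q|\le4\sqrt{D\sigma}$ and $|m-m'|\le2\sigma$. Hence
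\[|\ell_i(m)|\le2\epsilon|m'-q|+\tfrac32|m-m'|\le9\sigma .\]
Since $|dw|\ge\epsilon|dy|$, Lemma \ref{exit} yields a point $q'\in\Gamma$ whose lift is within distance $C_1(P)\sqrt\sigma$ of the lift of $q$. If $\sigma<1$, then either $q'\in\gamma$ or $d-t$ has at least doubled. We repeat this step; the distances are dominated by a geometric series. If we reach $\sigma=1$, we apply Lemma \ref{exit} once more, with $\Gamma=V\cap\partial W$ and $h=2D$. Altogether the lift of $q$ is within a distance $C(P)$ of $\tilde\gamma$.

\emph{Continuation.} Let $H(s,t)$ be the point at distance $\min(t,d(\gamma(s)))$ from $b$ on the geodesic to $\gamma(s)$. For $t=T:=\max d$ this is $\gamma(s)$. The map $H$ on $t_0\le t\le T$ is onto $W_{t_0}$, because geodesics can be prolonged to $\partial W$. Its fibers are connected. To see this, suppose the geodesics to $\gamma(s_1)$ and $\gamma(s_2)$ pass through $m$ and $s_1<s<s_2$. By planarity the geodesic to $\gamma(s)$ meets one of them at or beyond $m$, so by uniqueness it also passes through $m$.

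Suppose $H$ has been lifted for $t_1<t\le T$, starting from $\tilde\gamma$. The lift is constant on fibers, so it descends to $W_t$ for each $t>t_1$. By the estimate it stays in a compact subset of $M$. Since $p$ is a local homeomorphism, the lift of $H$ continues to $t_1$, and beyond if $t_1>t_0$. Thus it reaches $t_0$ and descends to $W_{t_0}$.
\end{proof}

\begin{cor}\label{inj}
Let $Z\subset M$ be open and connected, with $N^3>0$ and $|p|\le P$ on $Z$.
\begin{enumerate}
\item[\rm a)] If $Z$ is $C(P)$-deep, then $N$ is injective on $Z$.
\item[\rm b)] For $\eta>0$ there is $C=C(P,\eta)$ such that, if $Z$ is $C$-deep, any $m,m'\in Z$ are joined by a path within distance $C$ of $Z$ whose image under $p$ is within $\eta$ of the segment $[p(m),p(m')]$.
\end{enumerate}
\end{cor}
\begin{proof}
a) Suppose two points have the same image. Join them by a simple arc in $Z$ with polygonal image. The first self-intersection of the image gives a simple loop whose lift is not closed, contrary to Proposition \ref{filling}.

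b) Choose discs $B_1,B_2$, of radius bounded in terms of $P$ and $\eta$, which contain the segment in their interiors and whose intersection is within $\eta/2$ of it. Join $m$ to $m'$ by a path with simple polygonal image. By Proposition \ref{filling} each excursion from $B_1$ can be replaced by an arc of $\partial B_1$. Perturb the new path so that its image is again simple and polygonal, and do the same with $B_2$. The extreme points of $W\setminus\operatorname{int}B$ lie on $\gamma$, so each new arc lies in the convex hull of the excursion it replaces. The final path therefore stays as close to $B_1\cap B_2$ as we wish.
\end{proof}

\section{From Large Immersions to Straight Lines}\label{lines}
Let $\St$ be the universal cover of $S$. Let $f_j$ be $C^2$-immersions of open subsets of $\St$, such that each compact set lies in all but finitely many of the domains. Assume that the induced metrics tend to $g$ and the curvatures $K_j$ tend to $K$, uniformly on compact sets. After translating and passing to a subsequence, $f_j$ converges locally uniformly to a $1$-Lipschitz map $F:\St\to\R^3$.

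\begin{thm}\label{rigid}
There is a foliation of $\St$ by complete geodesics, each of which is mapped by $F$ isometrically onto a straight line. The foliation is invariant under every isometry $\gamma$ such that $f_j\circ\gamma=f_j$ for all $j$.
\end{thm}

\noindent The proof occupies this section. We rescale so that $K\le-2$. Then Section \ref{fill} applies to $f_j$ on any given ball once $j$ is large. To avoid repeated subsequences we fix a free ultrafilter. Limits are taken along it, and statements involving $j$ are meant for a set of $j$ belonging to it.

\subsection{Pieces}
\begin{defn}
A \emph{piece} is a sequence $Z=(Z_j)$ of nonempty connected open sets, all contained in one compact subset of $\St$, such that all $N_j(Z_j)$ lie in one compact subset of an open hemisphere. Its \emph{image} $N(Z)$ is the Hausdorff limit of the closures of the $N_j(Z_j)$. The piece is \emph{narrow} if $N(Z)$ lies in a great circle, and \emph{wide} otherwise. A bounded sequence of points $(m_j)$ is \emph{thin} if every piece containing it is narrow.
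\end{defn}

For a wide piece let $\Omega_Z$ be the interior of the convex hull of $N(Z)$. Note that if a piece with sufficiently small image meets a given piece, then their union is a piece.

\begin{lem}\label{pieces}
Let $Z$ be a piece.
\begin{enumerate}
\item[\rm a)] $N_j$ is injective on $Z_j$. If $Z$ is narrow, the area of $Z_j$ tends to $0$.
\item[\rm b)] If $Z$ is wide and $Q\subset\Omega_Z$ is compact, there is a piece $Z'\supset Z$ with $Q\subset N_j(Z'_j)$. Its image can be kept in any neighborhood of $\overline{\Omega_Z}$.
\item[\rm c)] If $Z$ is wide, every sequence in $Z$ lies in wide pieces with arbitrarily small image.
\item[\rm d)] If one sequence in $Z$ is thin, then all are.
\end{enumerate}
\end{lem}
\begin{proof}
a) follows from Corollary \ref{inj} a) and $|K_j|\ge1$.

b) Take a convex polygon with vertices in $N(Z)$ and with $Q$ in its interior. By Corollary \ref{inj} b) we can enlarge $Z$ by paths which follow its sides closely. The spherical image of the enlarged set then contains a simple closed polygonal curve surrounding $Q$. Fill it in by Proposition \ref{filling}.

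c) Let $x=\lim N_j(m_j)$, where $m_j\in Z_j$. Choose two sequences in $Z$ whose limit normals do not lie on one great circle with $x$. Join $m_j$ to them by the paths of Corollary \ref{inj} b), with $\eta$ very small. Stop the paths where their images leave a small disc about $x$, and thicken them slightly.

d) If some sequence in $Z$ is not thin, then by c) $Z$ is contained in a wide piece.
\end{proof}

\subsection{Regions without Thin Sequences}
The convexity argument in the next proof follows the global part of Efimov's proof \cite{KM}.

\begin{lem}\label{wide}
Let $C\subset\St$ be compact and connected, of positive area, and suppose it contains no thin sequence. Then
\[\int_C|K|\,dA\le2\pi\qquad\mbox{and}\qquad\lim\int_CN_j\,dA\ne0 .\]
\end{lem}
\begin{proof}
We first cover $C$ by finitely many wide pieces. List the pairs $(B_i,U_i)$, where $B_i\subset\St$ is an open ball of integer radius about a base point, and $U_i$ is an open spherical cap of rational radius less than $\pi/2$ with center in a countable dense set. Let $E^n_j$ be the union, over $i\le n$, of the components of $B_i\cap N_j^{-1}(U_i)$ of area at least $1/n$. For fixed $n$ these components form finitely many pieces, and they are wide by Lemma \ref{pieces} a).

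Suppose they fail to cover $C$ for every $n$. Then there are $n_j\to\infty$ and $m_j\in C\setminus E_j^{n_j}$. The sequence $(m_j)$ is not thin. By Lemma \ref{pieces} b), and since $K_j$ is locally bounded, it lies in a piece whose area does not tend to $0$. So $m_j\in E^n_j$ for some fixed $n$, a contradiction. Let $Z^1,\dots,Z^k$ be wide pieces which meet $C$ and cover it.

By a \emph{sheet} we mean a small open disc $U\subset\mathbb S^2$ together with continuous right inverses $\lambda_j$ of $N_j$ on $U$, all with values in one compact set. Glue two sheets over $x$ whenever $\lambda_j(x)=\lambda_j'(x)$. In that case $\lambda_j=\lambda'_j$ on all of $U\cap U'$. We obtain a Hausdorff space $\Sigma$ with a local homeomorphism $\pi:\Sigma\to\mathbb S^2$. By Lemma \ref{pieces} a) and b), each wide piece $Z$ determines a section of $\pi$ over $\Omega_Z$, and enlarging $Z$ extends this section. By Lemma \ref{pieces} c), two wide pieces which meet have their sections in the same component of $\Sigma$. Since $C$ is connected, the sections of $Z^1,\dots,Z^k$ lie in one component $\Sigma_0$.

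Consider a path in $\Sigma_0$ which projects into an open hemisphere. It is covered by finitely many small sheets, and the union of their images is a wide piece $Z$. Since $\Omega_Z$ is convex, the ends of the path are joined by a lift of the shortest arc between their projections.

Now take any two points of $\Sigma_0$, over $x$ and $x'\ne-x$. Join them by a polygonal path with short sides whose projection avoids $-x$. The point $x$ and any one side lie in an open hemisphere. So by induction on the number of sides, the two points are joined by a lift of the shortest arc. Hence $\pi$ is injective on $\Sigma_0$, and the cone over $\Omega=\pi(\Sigma_0)$ is convex. If $\Omega=\mathbb S^2$, finitely many sheets would give a right inverse of $N_j$ on the whole sphere. Its image would be open and compact in $\St$, which is impossible. So $\Omega$ lies in an open hemisphere $\{\langle x,\nu\rangle>0\}$.

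Choose large compact sets $Q_i\subset\Omega_{Z^i}$. By Lemma \ref{pieces} a), the part of $Z^i_j$ where $N_j\notin Q_i$ has arbitrarily small total curvature and area in the limit. On the union of the remaining parts $N_j$ is injective, with values in a fixed compact subset of $\Omega$. This gives the first assertion. On that union $\langle N_j,\nu\rangle$ has a positive lower bound, and on all of $C$ it is at least $-o(1)$. This gives the second.
\end{proof}

\begin{rem}
If $f_j=f$ is one immersion of all of $\St$, there are no thin sequences. Lemma \ref{wide} then bounds the area of $\St$ by $2\pi$, which is absurd. This proves Efimov's Theorem.
\end{rem}

\subsection{Thin Sequence to Straight Segment}
Let $(m_j)$ be thin, with limit $m$. Use graph coordinates with pole $\lim N_j(m_j)$. Let $Z_j$ be the component containing $m_j$ of the set where $|p|<10$ in the unit ball about $m$. Then $Z$ is a narrow piece. Its area tends to $0$, so $Z_j$ is not the whole ball and $N(Z)$ is not a point. Thus $N(Z)$ lies in exactly one great circle $e^\perp$, $|e|=1$.

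The same holds with $10$ replaced by any smaller number. Taking unions, we see that every piece containing $(m_j)$ has its image in $e^\perp$. We call $\pm e$ the \emph{axis} of $(m_j)$. All sequences in $Z$ are thin and have this axis.

\begin{lem}\label{rod}
There is a unit speed geodesic $c:[-l,l]\to\St$ with $c(0)=m$ and $F(c(t))=F(m)+te$. It is a uniform limit of paths in $Z_j$. The number $l>0$ has a positive lower bound when $m$ ranges over a compact set.
\end{lem}
\begin{proof}
Write $y=(u,v)$, with the $v$-axis in the direction $e$. On $Z_j$ we have $|\phi_v|\le\delta$, where $0<\delta=\delta_j\to0$. We also have $-\det A\le\beta^2$, where $\beta\ge100$ depends only on a bound for $K$ near $m$. We take $l=1/(6\beta)$. Segments on which $v$ is constant are called horizontal.

Consider the largest open coordinate square centered at $m_j$, of side $2r$, on which $y$ has an inverse with $|\phi_u|<5$. The area of $Z_j$ tends to $0$, so $r\to0$, and $|\phi_u|=5$ at some point of the closed square. Compare the horizontal chord through this point with the one through $m_j$. The means of $\phi_u$ over the two chords differ by at most $\delta$, and $\phi_u(m_j)\to0$. So on one of them $\phi_u$ oscillates by at least $2$. Hence there are a horizontal segment $J_0$ and a function $\psi=\pm(\phi-c_0u)$, $|c_0|\le4$, such that $|\psi_u|\le1$ on $J_0$, with $\psi_u=-1$ at the left end and $\psi_u=1$ at the right end.

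For $a>0$ call a horizontal segment $J=[u^-,u^+]$ \emph{$a$-admissible} if $\psi_u(u^\pm)=\pm a$ and $u^\pm$ minimizes $\psi\mp au$ on $J$. Thus $J_0$ is $1$-admissible. For such a segment put
\[\mu^\pm=\min_J(\psi\mp au),\qquad Y=\frac{\mu^--\mu^+}{2a},\qquad\Theta=\min_J\psi-\frac{\mu^++\mu^-}2 .\]
The tangent lines at the two ends lie below the graph of $\psi$ and meet at $u=Y$. So $Y\in J$ and $0\le\Theta\le a|J|$.

Fix $j$, let $\Lambda=\sup_{Z_j}|\psi_{vv}|$, and let $\Delta>0$ be sufficiently small, depending on $f_j$ and $\delta$. We pass from an $a$-admissible $J$ to an $a'$-admissible $J'$, where $a'=a-3\beta\Delta$. If $|J|>1/\beta$, put $\hat J=J$. Otherwise obtain $\hat J$ by raising $J$ by $\Delta$ and lengthening it by $\Lambda\Delta$ at each end.

At the ends of $J$ we have $\psi_{uu}\ge0$. Since $\psi_{uv}^2\le\beta^2+\psi_{uu}\psi_{vv}$, it follows that $|\psi_{uv}|\le\beta+\Lambda\psi_{uu}$ there. So in both cases $\psi_u\ge a-2\beta\Delta>a'$ at the right end of $\hat J$, and likewise $\psi_u<-a'$ at the left end. The minima of $\psi\mp a'u$ on $\hat J$ are therefore attained at interior points $u'^\pm$, and $u'^-<u'^+$. Let $J'=[u'^-,u'^+]$. It contains the minimum points of $\psi$ on $\hat J$.

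Starting from $J_0$ we make $\lfloor l/\Delta\rfloor$ steps, so that always $a\ge\frac12$. At an interior extremum of $\psi_u$ on $\hat J$ we have $\psi_{uu}=0$, hence $|\psi_{uv}|\le\beta$. On the added ends $|\psi_u|\le\frac32$. Thus $\max(\frac32,\max_J|\psi_u|)$ grows by at most $2\beta\Delta$ in each step, and $|\psi_u|\le2$ throughout.

Passing from $J$ to $\hat J$ changes the minima of $\psi$ and of $\psi\mp au$ by at most $\delta\Delta+O(\Delta^2)\le2\delta\Delta$. Replacing $a$ by $a'$ adds $\pm3\beta\Delta u$ to $\psi\mp au$. With the origin of $u$ placed at $Y$ we find
\[|Y'-Y|\le(4\delta+6\beta|\hat J|)\Delta .\]
Evaluating at $u'^\pm$ gives $\mu'^\pm\ge\mu^\pm-2\delta\Delta\pm3\beta\Delta u'^\pm$, and so
\[\Theta'\le\Theta+4\delta\Delta-\tfrac32\beta|J'|\Delta .\]
Initially $\Theta\le2r$, and always $\Theta\ge0$. Hence $\sum|J|\Delta=o(1)$ as $j\to\infty$. It follows that the total variation of $Y$ is $o(1)$. It also follows that the steps with $\hat J=J$ number $o(1)/\Delta$.

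The points $Y$ are thus joined by a staircase path along which $v$ increases by $l-o(1)$ and $u$ has variation $o(1)$. All segments used have length at most $2/\beta$, and on them $|p|\le7$. So they remain within distance $\frac12$ of $m$, in a compact part of $Z_j$, and by induction every step is well defined.

We do the same with decreasing $v$. The resulting paths have length $2l+o(1)$, and their images converge to the segment $F(m)+te$, $|t|\le l$. Since $F$ is $1$-Lipschitz, their limit is a geodesic.
\end{proof}

\subsection{The Foliation}
\begin{proof}[Proof of Theorem \ref{rigid}]
Suppose $c_1$ ends where $c_2$ begins, both have unit speed, and $F$ has derivative $e$ along both. Then their union is a geodesic, because $F$ is $1$-Lipschitz.

Each point of the segment in Lemma \ref{rod} is a limit of a thin sequence with axis $\pm e$. So the segment prolongs to a complete geodesic with the same property, along which $F$ has derivative $e$. Two such geodesics cannot cross. If they did, the approximating paths of Lemma \ref{rod} at the crossing point would meet. The two axes would then agree, and by the first remark so would the geodesics.

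Let $T$ be the closure of the union of these geodesics. It is a union of disjoint complete geodesics, each mapped isometrically onto a line. This family has the asserted invariance, since an isometry preserving all $f_j$ preserves thin sequences and their axes. It remains to show that $T=\St$.

Suppose $G$ is a component of $\St\setminus T$. It is convex and bounded by geodesics of $T$, and its compact subsets contain no thin sequence. By Lemma \ref{wide}, $\int_G|K|\,dA\le2\pi$. Any $k$ ideal points of $G$ span an ideal polygon with $\int|K|\,dA=(k-2)\pi$. So $G$ is an ideal triangle or quadrilateral.

The distance between adjacent sides of $G$ tends to $0$ toward their common vertex. Hence $F$ maps all sides to one line $L$, and the distance from $F$ to $L$ tends to $0$ at the vertices. Since $K_j<0$, every affine function of $f_j$ satisfies the maximum principle. This passes to the limit, so $F(G)\subset L$. For a closed disc $C\subset G$, Stokes' Theorem and the uniform Lipschitz bound now give
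\[\lim\int_CN_j\,dA=\lim\frac12\oint_{\partial C}f_j\times df_j=\frac12\oint_{\partial C}F\times dF=0 .\]
This contradicts Lemma \ref{wide}.
\end{proof}

\section{Poznyak Theory}\label{poz}
For the plane the next theorem is Poznyak's \cite{P}. We use his small parameter method, with initial data chosen so that a cylinder closes up.

\begin{thm}\label{exist}
If $S$ is a plane or a cylinder, every compact subset of $S$ has a neighborhood with a smooth isometric immersion in $\R^3$.
\end{thm}
\begin{proof}
The compact set lies in an annulus with coordinates in which
\[g=dr^2+G^2d\theta^2,\qquad G(0,\theta)=1,\qquad\theta\in\R/L\mathbb Z,\]
and $r$ ranges over a compact interval containing $0$. For the plane, take as the curve $r=0$ a small geodesic circle away from the set. For the cylinder take the closed geodesic, if there is one. If there is none, the generator of the deck group fixes an ideal point. Its displacement function is smooth and convex, and increases from $0$ to $\infty$ along each geodesic from that point. A low level curve of it then bounds a convex end and can be used.

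Put $K=-k^2$, and let $\ell,m,n$ be the coefficients of the second fundamental form. The Gauss and Codazzi equations are
\[\ell n-m^2=-k^2G^2,\qquad(Gm)_r=G\ell_\theta,\qquad(n/G)_r=(m/G)_\theta+G_r\ell .\]
The first is solved by
\[n=\frac G{\epsilon v},\qquad m=-\frac{Gu}v,\qquad\ell=\frac{\epsilon G\,q}v,\qquad q=u^2-k^2v^2 .\]
The other two become
\begin{align*}
v_r+\epsilon(uv_\theta-vu_\theta)&=-\epsilon^2GG_rvq,\\
u_r+\epsilon(uu_\theta-k^2vv_\theta)&=-\frac{2G_r}Gu+\epsilon(k^2)_\theta v^2-\epsilon\frac{G_\theta}Gq-\epsilon^2GG_ruq .
\end{align*}
This system is symmetric hyperbolic after the first equation is multiplied by $k^2$. For $\epsilon=0$ it has the solution $(v,u)=(1,0)$. Smooth solutions of such systems persist on a compact interval under small changes of the coefficients and data \cite{K}. So for small $\epsilon$ there is a smooth solution on the annulus with $v>0$ and with
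\[v=\frac1{\cos\alpha},\qquad u=\frac{\alpha'}{\cos\alpha}\qquad\mbox{at }r=0,\qquad\mbox{where }\sin\alpha(\theta)=\epsilon G_r(0,\theta).\]

Bonnet's Theorem gives an isometric immersion of the universal cover of the annulus. By the choice of data, the curve $r=0$ is mapped to a circle of radius $\epsilon$, and $N$ makes the angle $\alpha$ with its principal normal. Choose $\epsilon$ so that $L/(2\pi\epsilon)$ is an integer. Then position and frame are $L$-periodic along this curve. By uniqueness in Bonnet's Theorem the immersion descends to the annulus.
\end{proof}

\section{A Compact Version of Efimov's Theorem}\label{compact}
\subsection{No Invariant Geodesic Foliations}
\begin{lem}\label{cyclic}
If the deck group of $S$ preserves a foliation of $\St$ by complete geodesics, then it is cyclic (possibly trivial).
\end{lem}
\begin{proof}
Take points $A,B,C$ on three distinct leaves. Every leaf through a point of the segment $AB$ meets $AC$ or $BC$. Both conditions define nonempty closed subsets of $AB$, so some leaf meets all three segments. It must pass through one of the three points and separate the other two. Hence the leaves are linearly ordered by separation.

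The closed half-planes on the positive side of the leaves are nested and have empty intersection. Their arcs at infinity have a common point. They cannot have two, since the geodesic joining these would lie in every half-plane. The same holds on the negative side. So the deck group preserves a set of one or two ideal points, and a subgroup $\Gamma_0$ of index at most two fixes an ideal point.

If $\Gamma_0$ preserves a horocycle at this point, it acts freely and properly on a line. Otherwise it contains an element with an axis ending at this point, and by discreteness all of $\Gamma_0$ preserves that axis \cite{EO}. In both cases $\Gamma_0$ is cyclic. The deck group is torsion free, so it is cyclic too.
\end{proof}

\subsection{The Theorem}
\begin{thm}[Compact Efimov Theorem]\label{main}
Let $(S,g)$ be a complete surface with $K\le-1$ whose fundamental group is not cyclic. Then there is a compact domain $D\subset S$ which has no $C^2$ isometric immersion in $\R^3$. The same holds for every smooth metric on $D$ sufficiently $C^2$-close to $g$.
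\end{thm}
\begin{proof}
Exhaust $S$ by compact domains $D_j$. If the theorem fails, each $D_j$ carries a metric within $1/j$ of $g$ in $C^2$ which has a $C^2$ isometric immersion. The lifts of these immersions to $\St$ are invariant under the deck group and satisfy the assumptions of Section \ref{lines}. Theorem \ref{rigid} gives an invariant foliation by complete geodesics, contrary to Lemma \ref{cyclic}.
\end{proof}

\begin{cor}
For orientable $S$ the four properties in the Introduction are equivalent.
\end{cor}
\begin{proof}
Item 1 implies item 2. The implications from 2 to 3, from 3 to 4 and from 4 to 1 are Theorem \ref{rigid}, Lemma \ref{cyclic} and Theorem \ref{exist}.
\end{proof}

\begin{rem}
Theorem \ref{main} does not assume orientability. The M\"obius band is the only topological type which we leave undecided.
\end{rem}

\section{Pseudo-spherical Examples: The Bobbin and the Pair of Pants}\label{ex}
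The hyperbolic cylinder has the metric $dr^2+\cosh^2r\,d\theta^2$, $\theta\in\R/L\mathbb Z$. With $\epsilon=L/(2\pi j)$, Minding's surface of revolution
\[f_j(r,\theta)=\Big(\epsilon\cosh r\cos\frac\theta\epsilon,\ \epsilon\cosh r\sin\frac\theta\epsilon,\ \int_0^r\sqrt{1-\epsilon^2\sinh^2s}\;ds\Big)\]
immerses the part $\epsilon|\sinh r|<1$ isometrically. These parts exhaust the cylinder, and the limit is $F(r,\theta)=(0,0,r)$. The leaves of Theorem \ref{rigid} are the geodesics $\theta=\mathrm{const}$. The example shows that $F$ need not be an immersion.

Now take the complete hyperbolic sphere with three cusps. Cut off the cusps along horocycles of length $\eta$. What remains is a compact pair of pants with $K=-1$ and area $2\pi-3\eta$. By Theorem \ref{main}, for all sufficiently small $\eta$ it has no $C^2$ isometric immersion in $\R^3$. Yet by Theorem \ref{exist} every compact part of its universal cover has a smooth one.

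\end{document}
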